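\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}

\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Bound states and scattering]{Bound states and the absolutely continuous spectrum in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine how fast the negative eigenvalues $-E_n$ of $-\Delta\pm V$ on $\R^d$, $d\ge 2$, must
converge to zero to force absolutely continuous spectrum on $[0,\infty)$. The exact condition is
$\sum n^{1/d-1}E_n^{1/2}<\infty$. For the moments $\sum E_n^{\gamma}$, this replaces Safronov's
exponent $\gamma=1/2$ by the optimal range $\gamma<d/2$, and in this range we also prove that the wave operators
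exist. We start from oscillation theory, applied to both signs of the coupling at once.
\end{abstract}
\maketitle

\section{Introduction}
A \textit{Schr{\"o}dinger operator} with a bounded potential $V:\R^d\to\R$ has a natural companion,
obtained by reversing the sign of $V$. We consider the pair
\[
H_{\pm} = -\Delta \pm V(x)
\]
on $L^2(\R^d)$, and we write $H=H_+$, $H_0=-\Delta$. No decay or smoothness is required of $V$.
Our standing assumption is instead that both operators have discrete spectrum below zero.
We merge their negative eigenvalues, with multiplicities, into a single list
\[
-E_1\le -E_2\le \ldots ,
\]
which is continued by zeros if it is finite.

The problem is to find the rates of decay of $E_n$ that force $H$ to have absolutely continuous
spectrum on all of $[0,\infty)$. The eigenvalues of $H$ alone cannot do this, as $V\equiv 1$ shows.

That bound states restrict the rest of the spectrum was discovered by Killip-Simon \cite{KS}, and the subject
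was developed in \cite{DHKS,DK}. On the half line, the problem was solved by
Damanik-Remling \cite{DR}. There the condition
\begin{equation}
\label{half}
\sum E_n^{1/2}<\infty
\end{equation}
implies that $[0,\infty)$ is an essential support of the absolutely continuous spectrum, and the
exponent cannot be increased. In higher dimensions, Safronov first treated operators without
bound states \cite{Saf1} and later obtained the same conclusion from \eqref{half} for every $d$ \cite{Saf2}.
This is the strongest earlier result that we know of. It leaves open what the correct
condition is when $d\ge 2$. The answer depends on the dimension.
\begin{Theorem}
\label{T1.1}
Let $d\ge 2$ and suppose that
\begin{equation}
\label{main}
\sum_{n\ge 1} n^{1/d-1}E_n^{1/2} <\infty .
\end{equation}
Then the absolutely continuous part of $H$ is unitarily equivalent to $H_0$.
\end{Theorem}
So the absolutely continuous spectrum has infinite multiplicity at almost every positive energy.
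No weaker bound on the $E_n$ guarantees any absolutely continuous spectrum at all.
\begin{Theorem}
\label{T1.2}
Let $d\ge 2$, and let $e_n>0$ be a non-increasing sequence with $\sum n^{1/d-1}e_n^{1/2}=\infty$.
Then there is a smooth radial potential $V$, tending to zero at infinity,
such that $E_n\le e_n$ for all $n$ and $\sigma_{ac}(H)=\emptyset$.
\end{Theorem}
The dividing line runs through the hydrogen atom, since a Coulomb tail produces
eigenvalues of size $n^{-2/d}$. This is also where the usual wave operators cease to exist,
and a slightly stronger hypothesis does produce them.
\begin{Theorem}
\label{T1.3}
Let $d\ge 2$ and suppose that
\begin{equation}
\label{mainlog}
\sum_{n\ge 1} n^{1/d-1}E_n^{1/2}\log^2 n <\infty .
\end{equation}
Then the strong limits of $e^{itH}e^{-itH_0}$ as $t\to\pm\infty$ exist on $L^2(\R^d)$.
\end{Theorem}
If $\sum E_n^{\gamma}<\infty$, then $E_n=O(n^{-1/\gamma})$. Thus Theorems \ref{T1.1} and \ref{T1.3}
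apply for all $0<\gamma<d/2$. Both conclusions can fail at $\gamma=d/2$, by Theorem \ref{T1.2}
with $e_n=n^{-2/d}\log^{-2}(n+1)$. We do not know whether the logarithm in
\eqref{mainlog} is needed, and we make no claim about completeness or embedded singular spectrum.

As an illustration, suppose that the bounded function $V$ equals $\dv B+Q$, with
$|B|^2+|Q|\in L^s(\R^d)$ for some $d/2<s<d$. Then $H_{\pm}\ge -\frac{1}{2}\Delta-2|B|^2-|Q|$,
and the Lieb-Thirring inequality gives $\sum E_n^{s-d/2}<\infty$. So the wave operators exist.
This covers $|B(x)|\le C(1+|x|)^{-1/2-\epsilon}$. For potentials of this kind in $\R^3$, Denisov
found the absolutely continuous spectrum \cite{Den1}, and he constructed wave operators for
a related wave equation \cite{Den2}. See \cite{CK,DM} for wave operators with
slowly decaying potentials in one dimension.

Our point of departure is the way Remling-Scarbrough \cite{RS} compare a canonical system with its
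diagonal part. They take the Pr{\"u}fer equations at $t$ and at $-t$, both
non-oscillatory, and combine them so that the terms of indefinite sign are absorbed. After a Riccati
substitution, what remains is a positivity property of a Schr{\"o}dinger operator whose potential is minus a square.
With $V$ in the role of the indefinite term, this reasoning leads to the following comparison result.
We write $\HH^s$ for the $L^2$ Sobolev spaces, and $L$ always runs through $1,2,4,8,\ldots$
\begin{Theorem}
\label{T1.4}
Suppose that $|V|\le 1$. There are a constant $C_0=C_0(d)$, unions $U_L$ of $N_L$ open balls of radius $L$, with
\begin{equation}
\label{count}
N_L\le C_0\, \#\{ n: E_n>(2L)^{-2} \} ,
\end{equation}
and a continuous real vector field $A$ such that
\begin{equation}
\label{ric}
V=\dv A+|A|^2-q , \qquad q=C_0\sum_L L^{-2}1_{U_L} ,
\end{equation}
and
\begin{equation}
\label{comp}
\int |A|^2|f|^2\, dx \le \int \left( 8|\nabla f|^2+4q|f|^2\right) dx \qquad (f\in \HH^1).
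\end{equation}
\end{Theorem}
The ingredients of Theorem \ref{T1.4} also have a history in the Schr{\"o}dinger setting. The equations for
$V$ and $-V$ were played off against each other in \cite{DK,DR,Saf1,Saf2}, inequalities
like \eqref{comp} appear in \cite{JMV}, and lengths are assigned to bound states in \cite{DR,Saf2}.

The new part of the argument is the passage from Theorem \ref{T1.4} to the spectrum. The earlier proofs use
sum rules or entropy bounds, in which each bound state costs $E_n^{1/2}$, and this leads to \eqref{half}.
We use the wave equation instead. We tilt the light cone until the energy flux through it
dominates the negative term $-q$, and we show that under \eqref{main} the tilted cone stays
at a finite distance from the original one in almost every direction.

Section 2 contains the oscillation theory and the construction of the sets $U_L$. In Section 3, we prove
Theorem \ref{T1.4} and compare the two cones. Theorems \ref{T1.1} and \ref{T1.3} are proved
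in Section 4, and the potential of Theorem \ref{T1.2} is built in Section 5.

\section{Oscillation theory}
In Sections 2--4, we assume that $d\ge 2$ and $|V|\le 1$. The latter can be arranged by rescaling $x$,
which multiplies all $E_n$ by the same constant. We write $r=|x|$ and $\omega=x/r\in S$, where
$S$ is the unit sphere. The constants implied by $\lesssim$ may depend on $d$, $V$, and fixed auxiliary
data, but not on the parameters $L$, $R$, $s$, $t$ or the vector $v$ below.

In $\R^d$, non-oscillation is expressed by the Allegretto-Piepenbrink theorem
\cite[Theorem 2.12]{CFKS}: if $P$ is bounded and real and $-\Delta+P\ge 0$, then $-\Delta u+Pu=0$ has a
solution $u>0$ on $\R^d$. By elliptic regularity, $u\in C^1\cap\HH^2_{loc}$. To apply this, we need
a function $q$ with
\begin{equation}
\label{pos}
H_++q\ge 0, \qquad H_-+q\ge 0 .
\end{equation}

Let $Q_{\pm}(f)=\int (|\nabla f|^2\pm V|f|^2)\, dx$. Call $\ell>0$ \textit{admissible at} $x$ if
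\[
Q_{\pm}(f)\ge -\ell^{-2}\|f\|^2
\]
for both signs and all $f\in C_0^{\infty}(B(x,\ell))$. Let $\ell(x)\ge 1$ be the supremum
of the admissible lengths. If $\ell(x)=\infty$ somewhere, then $H_{\pm}\ge 0$, and we take all $U_L$ empty.
Otherwise the admissible lengths at $x$ form the interval $(0,\ell(x)]$, and comparison of nested balls shows that
$|\ell(x)-\ell(y)|\le |x-y|$.

Choose a maximal disjoint family of balls $B(x_j,\ell_j/10)$, with $\ell_j=\ell(x_j)$. For each $x$ there is then a $j$ with
\[
|x-x_j|<\frac{\ell(x)+\ell_j}{10}\le \frac{2\ell_j+|x-x_j|}{10} ,
\]
so the balls $B(x_j,\ell_j/4)$ cover $\R^d$. On $B_j=B(x_j,\ell_j/2)$, we have $\ell_j/2\le\ell(x)\le 3\ell_j/2$.
By comparing volumes, we see that the overlap of the $B_j$ is bounded in terms of $d$. Hence there are real
$\chi_j\in C_0^{\infty}(B_j)$ with $\sum\chi_j^2=1$ and $\sum|\nabla\chi_j|^2\le C(d)\ell^{-2}$.
The IMS formula \cite[Theorem 3.2]{CFKS} gives
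\begin{align*}
Q_{\pm}(f) & =\sum_j Q_{\pm}(\chi_jf)-\int \sum_j|\nabla\chi_j|^2|f|^2\, dx \\
& \ge -\left( C(d)+\frac{9}{4}\right) \int \ell^{-2}|f|^2\, dx .
\end{align*}
Let $U_L$ be the union of the balls $B(x_j,L)$ with $L\le\ell_j<2L$, and let $N_L$ be their number.
These balls contain the corresponding $B_j$, so $\ell^{-2}\le 4\sum L^{-2}1_{U_L}$. Thus \eqref{pos} holds
for the $q$ of \eqref{ric} if $C_0$ is large enough.

If $L\le\ell_j<2L$, then $2L$ is not admissible at $x_j$. So $B(x_j,2L)$ supports a normalized function on which $Q_+$ or $Q_-$
is less than $-(2L)^{-2}$. The centers are at least $L/5$ apart, so a proportion $c(d)>0$
of these balls can be chosen pairwise disjoint. Now the min-max principle for $H_+\oplus H_-$
gives \eqref{count}, after increasing $C_0$ if necessary.
In particular, each $U_L$ is bounded. The function $q$ is therefore bounded, lower semicontinuous,
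and tends to zero at infinity.

Our hypotheses will be used only through the numbers
\[
\epsilon_L=\frac{N_L^{1/d}}{L} , \qquad
\delta(R)=\frac{1}{R}+\sum_L \epsilon_L\min\left\{ 1, \left( \frac{L^{d+1}}{R}\right)^{1/2}\right\} .
\]
Since $N^{1/d}\le\sum_{n\le N}n^{1/d-1}$, we obtain from \eqref{count} that
\[
\sum_L\epsilon_L\lesssim \sum_n n^{1/d-1}\sum_{L:\, 2LE_n^{1/2}>1}\frac{1}{L}\lesssim \sum_n n^{1/d-1}E_n^{1/2} .
\]
If a factor $\log^2L$ is inserted, the inner sum is $\lesssim E_n^{1/2}\log^2n+1/n$, as we see by
splitting it at $L=n^2$. So \eqref{mainlog} implies that $\sum\epsilon_L(1+\log^2L)<\infty$.
For $R\ge 1$, the minimum in $\delta(R)$, multiplied by $\log^2R$, is $\lesssim 1+\log^2L$.
Dominated convergence now shows that, as $R\to\infty$,
\begin{equation}
\label{delta}
\delta(R)\to 0 \ \textrm{ under \eqref{main}}, \qquad \delta(R)\log^2R\to 0 \ \textrm{ under \eqref{mainlog}} .
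\end{equation}

\section{Comparison results}
\begin{proof}[Proof of Theorem \ref{T1.4}]
By \eqref{pos}, there are positive solutions $u_{\pm}$ of $-\Delta u+(q\pm V)u=0$. The continuous
fields $A_{\pm}=\nabla u_{\pm}/u_{\pm}$ satisfy the Riccati equations
\[
\dv A_{\pm}+|A_{\pm}|^2=q\pm V .
\]
So \eqref{ric} holds with $A=A_+$. When we add the two equations, $V$ drops out:
\[
\dv (A_++A_-)+|A_+|^2+|A_-|^2=2q .
\]
Multiply by $|f|^2$, with $f\in C_0^{\infty}$, and integrate by parts. This gives
\[
\int (|A_+|^2+|A_-|^2)|f|^2 \le 2\int q|f|^2+2\int (|A_+|+|A_-|)|f|\, |\nabla f| .
\]
Now $2|A_{\pm}|\,|f|\,|\nabla f|\le\frac{1}{2}|A_{\pm}|^2|f|^2+2|\nabla f|^2$, and \eqref{comp} follows for these $f$.
It extends to $\HH^1$ by density.
\end{proof}
Put $Df=\nabla f-Af$. By \eqref{comp}, $D$ is bounded from $\HH^1$ to $L^2$, and by \eqref{ric},
\begin{equation}
\label{form}
\langle Hf_1,f_2\rangle=\int \left( Df_1\cdot\overline{Df_2}-qf_1\overline{f_2}\right) dx
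\qquad (f_1\in\HH^2,\ f_2\in\HH^1) .
\end{equation}
Scalar products are linear in the first argument.

The tilted cones will be the graphs $t=s+\phi(x)$. We build $\phi$ from a distance function
of Agmon type \cite{Ag}, which we must compare with the Euclidean distance.
\begin{Lemma}
\label{L3.1}
Assume \eqref{main} and fix $M\ge 1$. For all large $R$, there is a Lipschitz function $\phi$ on $\R^d$, equal to $R$
on $r\le R$, such that $h=r-\phi$ and $p=1-|\nabla\phi|^2$ satisfy
\begin{equation}
\label{p}
0\le h\le r/2, \qquad p=2\partial_rh-|\nabla h|^2\ge Mq+|\nabla h|^2
\end{equation}
almost everywhere on $r>R$. In this region, $h(r\omega)$ is non-decreasing in $r$, and its limit $h_{\infty}(\omega)$ obeys
\begin{equation}
\label{hinf}
\int_{r>R} p\, r^{1-d}\, dx\le 2\int_S h_{\infty}\, d\omega\lesssim\delta(R) .
\end{equation}
\end{Lemma}
\begin{proof}
Take $R$ so large that $4Mq\le 1$ on $r\ge R$. Let $n(x)=1-2Mq(x)$ for $r>R$ and $n(x)=0$ otherwise.
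Define $\phi_0(x)-R$ as the infimum of the arc length integrals of $n$ over all polygonal paths from $0$ to $x$.
Then $\phi_0$ has Lipschitz constant at most $1$, and $R\le\phi_0\le\max\{r,R\}$. On $r>R$, the function
$n$ is upper semicontinuous, so $|\nabla\phi_0|\le n$ almost everywhere there. We set
\[
\phi=\frac{1}{2}\left( \phi_0+\max\{r,R\}\right) .
\]
For $r>R$, we have $2\nabla\phi=\omega+\nabla\phi_0$ and $2\nabla h=\omega-\nabla\phi_0$. Hence
\[
|\nabla\phi|^2+|\nabla h|^2=\frac{1+|\nabla\phi_0|^2}{2}\le\frac{1+n}{2}=1-Mq .
\]
Since $\nabla\phi=\omega-\nabla h$, this proves \eqref{p}. The Lipschitz bound on $\phi_0$ makes $h$
monotone along rays, and the first inequality of \eqref{hinf} follows from $p\le 2\partial_rh$.

To prove the second one, fix $\omega\in S$ and $\rho>R$. When computing $\phi_0(\rho\omega)$, we may discard the part
of a path before its last visit to $r\le R$. So consider paths $y(\sigma)$, $0\le\sigma\le\Lambda$,
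parametrized by arc length, that run from the sphere $r=R$ to $\rho\omega$ through the region $r>R$.
Let $\Gamma=\Lambda-(\rho-R)\ge 0$ be the excess length. Then
\[
2h(\rho\omega)=\sup_{\textrm{paths}}\left( 2M\int_0^{\Lambda}q(y(\sigma))\, d\sigma-\Gamma\right) .
\]
Every point $y$ of the path satisfies $\Lambda\ge (|y|-R)+(\rho-y\cdot\omega)$, or, equivalently,
\begin{equation}
\label{parab}
\left| \frac{y}{|y|}-\omega\right|^2\le\frac{2\Gamma}{|y|} .
\end{equation}

Let $m(\sigma)=\max_{\sigma'\le\sigma}|y(\sigma')|$. Then $0\le m'\le 1$ and $\int (1-m')\, d\sigma\le\Gamma$,
and $m'=0$ where $m\not=|y|$. Let $X_L$ be the set of the radii $|y|$ of those points of the path that lie in $U_L$.
Splitting $d\sigma=(1-m')\, d\sigma+dm$, we find that
\[
2M\int_0^{\Lambda}q(y(\sigma))\, d\sigma\le\frac{\Gamma}{2}+C_1\sum_L\frac{|X_L|}{L^2} , \qquad C_1=2MC_0 .
\]
Fix $c_0>0$ with $c_0\sum\epsilon_L\le 1/2$. The quantity under the supremum is then at most $\sum I_L$, where
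\[
I_L=C_1L^{-2}|X_L|-c_0\epsilon_L\Gamma .
\]
We will bound each $I_L$ by a function of $\omega$ that depends neither on the path nor on $\rho$.
We may assume that $N_L\ge 1$.

Let $T,\theta>0$. For each of the $N_L$ balls, consider the directions within distance $\theta$ of $y/|y|$
for some point $y$ of the ball with $|y|\ge T$. They lie in a spherical cap of radius
$2\theta+4L/T$. If $\nu(\omega)$ counts the caps that contain $\omega$, then
\begin{equation}
\label{caps}
\int_S\nu\, d\omega\lesssim (\epsilon_LL)^d\left( \theta+\frac{L}{T}\right)^{d-1} .
\end{equation}
Note also that a single ball contributes at most $2L$ to $|X_L|$.

First take $T=\epsilon_LL^2$ and $\theta^2=2C_1/(c_0\epsilon_LL^2)$. By \eqref{parab}, the points of the path with
$|y|\ge 2\Gamma/\theta^2$ have directions within $\theta$ of $\omega$. Therefore
$|X_L|\le T+2\Gamma/\theta^2+2L\nu(\omega)$. Our choice of $\theta$ makes $\Gamma$ cancel from $I_L$, and we obtain
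\[
I_L\le C_1\epsilon_L+2C_1\nu(\omega)/L .
\]
The $\epsilon_L$ are bounded, so $\theta+L/T\lesssim 1/(\epsilon_LL)$. By \eqref{caps}, the integral
of this bound over $S$ is $\lesssim\epsilon_L$.

If $L^{d+1}\le R$, we argue differently. Since $|X_L|\le 2LN_L$, we have $I_L\le 0$ unless $\Gamma\le C_2L^{d-1}$,
for a suitable constant $C_2$. Take $T=R$ and $\theta^2=2C_2L^{d-1}/R$. Then \eqref{parab} shows that
$I_L\le 2C_1\nu(\omega)/L$ for all paths. Now $L/T\lesssim\theta$, so the integral of this bound is
\[
\lesssim \epsilon_L^d\left( \frac{L^{d+1}}{R}\right)^{(d-1)/2}\lesssim\epsilon_L\left( \frac{L^{d+1}}{R}\right)^{1/2} .
\]
Summation over $L$ completes the proof of \eqref{hinf}.
\end{proof}

\section{Wave operators}
We assume \eqref{main} throughout this section. Let $K=(\max\{H,0\})^{1/2}$.
Fix $0<a<1$ and $\eta\in C_0^{\infty}(a,1/a)$ with $0\le\eta\le 1$. For $v\in L^2(\R^d)$, the function
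\begin{equation}
\label{u}
u(t)=e^{-itK}\eta(K)v
\end{equation}
solves $u_{tt}+Hu=0$, and each of its time derivatives is bounded in $\HH^2$, uniformly in $t$.
By Sobolev's inequality in the variable $t$, we may take $u$ and $Du$ to be smooth in $t$ for almost every $x$.
Moreover, $\int\sup_{t\in I}|u(t,x)|^2\, dx$ is bounded in terms of $\|v\|$ and the length of the interval $I$,
and the same holds for $u_t$ and $Du$. So these functions can be restricted to graphs.

Choose a Schwartz function $\kappa$ with $\int\kappa(\tau)e^{i\tau\lambda}\, d\tau=i/\lambda$ on $[a,1/a]$.
Then $u=\kappa*u_t$, with convolution in $t$. From now on, $\phi$, $h$, $p$ are the functions from Lemma \ref{L3.1}
for $M=1+2\|\kappa\|_1^2$. The derivative
\[
\mathcal Du=Du+u_t\nabla\phi
\]
is tangential to the tilted cones, and conservation of energy controls it there.
\begin{Lemma}
\label{L4.1}
For all large $R$ and all $s\in\R$,
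\[
\int\left( |\mathcal Du|^2+p|u|^2\right)\Big|_{t=s+\phi(x)}\, dx\lesssim\|v\|^2 .
\]
\end{Lemma}
\begin{proof}
It suffices to prove this with $\min\{\phi,N\}$ in place of $\phi$, with a constant independent of $N>R$,
and then to let $N\to\infty$. We keep the notation $\phi$, $p$, $\mathcal D$ for the truncated objects.
We still have $Mq\le p$ on $r>R$, because the truncation only raises $p$ to $1$.

Let $e=|u_t|^2+|Du|^2-q|u|^2$. By \eqref{form}, $\int e\, dx=2\|K\eta(K)v\|^2$ at all times.
Let $\Theta$ be a smooth real function that equals $0$ near $-\infty$ and $1$ near $+\infty$.
We use \eqref{form} with $f_1=u$, $f_2=\Theta(t-\phi)u_t$ and find that
\[
\frac{d}{dt}\int\Theta(t-\phi)\, e\, dx=\int\Theta'(t-\phi)\left( e+2\re\, \overline{u_t}\,\nabla\phi\cdot Du\right) dx .
\]
The last factor equals $|\mathcal Du|^2+p|u_t|^2-q|u|^2$. Integrate over $t\in\R$ and let $\Theta'$ approach
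the point mass at $s$. Since $\phi$ is bounded, the result is
\begin{equation}
\label{flux}
\int\left( |\mathcal Du|^2+p|u_t|^2-q|u|^2\right)\Big|_{t=s+\phi}\, dx=2\|K\eta(K)v\|^2 .
\end{equation}

Put $X=\sup_s\int p|u_t(s+\phi,x)|^2\, dx$. This is finite, again because $\phi$ is bounded.
From $u=\kappa*u_t$ and Minkowski's inequality, we obtain
\begin{equation}
\label{bohr}
\int p|u(s+\phi,x)|^2\, dx\le\|\kappa\|_1^2X .
\end{equation}
As $\phi$ is constant on $r\le R$ and $q\le p/M$ elsewhere, it follows that
\begin{equation}
\label{neg}
\int q|u(s+\phi,x)|^2\, dx\le\|q\|_{\infty}\|v\|^2+X/2 .
\end{equation}
Now \eqref{flux} shows that $X\le (2a^{-2}+\|q\|_{\infty})\|v\|^2+X/2$, so $X\lesssim\|v\|^2$. The claim follows
from \eqref{flux}--\eqref{neg}.
\end{proof}

Next, we introduce outgoing waves. Let $k=-i\, d/dr$ on $L^2(\R)$, so that $(e^{-itk}F)(r)=F(r-t)$.
Fix $f\in C^{\infty}(S)$ and a smooth $\chi$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Put
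\[
b_R(x)=\chi(r/R)\, r^{(1-d)/2}f(\omega), \qquad JF=b_1F(r), \qquad J_RF=b_RF(\phi) .
\]
The map $J$ is bounded from $L^2(\R)$ to $L^2(\R^d)$ and from $\HH^2(\R)$ to $\HH^2(\R^d)$.
We apply $J_R$ only to Schwartz functions, and then $J_RF\in\HH^1$ because $\phi\ge r/2$.

The difference $|F(r)-F(r-h)|$ is at most $2\|F\|_{\infty}$, and it is also at most $\int_0^{h_{\infty}}|F'(r-\tau)|\, d\tau$.
Multiplying these bounds and using \eqref{hinf}, we see that
\begin{equation}
\label{JJ}
\|JF-J_RF\|^2\lesssim\int_0^{2R}|F|^2\, dr+\|F\|_{\infty}\|F'\|_1\,\delta(R) .
\end{equation}

We have $\|\nabla b_R\|^2\lesssim 1/R$ and $\int q|b_R|^2\le\int p|b_R|^2\lesssim\delta(R)$.
Apply \eqref{comp} to $b_R-b_N$ and let $N\to\infty$. This gives $\|Ab_R\|^2\lesssim\delta(R)$, and thus
\begin{equation}
\label{w}
\|w\|^2\lesssim\delta(R), \qquad w:=\left( |Db_R|^2+p|b_R|^2\right)^{1/2} .
\end{equation}
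This step depends on the non-oscillation for both signs. The case $f=1$ also shows that
\begin{equation}
\label{Aint}
\int_{r>1}(|A|^2+q)\, r^{1-d}\, dx<\infty .
\end{equation}
\begin{Lemma}
\label{L4.2}
If $\varphi$ is continuous on $\R$ and vanishes at infinity, then $\varphi(H)J-J\varphi(k^2)$ is compact.
\end{Lemma}
\begin{proof}
For $F\in\HH^2(\R)$,
\[
(HJ-Jk^2)F=VJF-(\Delta b_1)F-\left( 2\partial_rb_1+\frac{d-1}{r}\, b_1\right) F' .
\]
Here $\Delta b_1\in L^2(\R^d)$, and the coefficient of $F'$ has compact support. By \eqref{ric} and \eqref{comp},
\[
\|Vy\|_{\HH^{-1}}\lesssim\|Ay\|+\|A\cdot\nabla y\|+\|qy\| .
\]
We use this for $y=JF$. In view of \eqref{Aint}, there is a fixed $\beta\in L^2(\R^d)$ with
\[
\|(HJ-Jk^2)F\|_{\HH^{-1}}\le\left\| \beta\, \bigl(|F(r)|+|F'(r)|\bigr)\right\| .
\]
If $F_n\to 0$ weakly in $\HH^2(\R)$, then $F_n,F'_n\to 0$ pointwise and boundedly, so the right-hand side tends to zero.
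Thus $HJ-Jk^2:\HH^2(\R)\to\HH^{-1}(\R^d)$ is compact. The resolvent identity now gives the claim for
$\varphi(\lambda)=(\lambda-z)^{-1}$, $z\notin\R$. The functions for which it holds form a closed algebra, so
the Stone-Weierstrass theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1.1}]
Let $\mathcal G$ be the set of functions $G$ with $\widehat G\in C_0^{\infty}(0,\infty)$. We will show that
\begin{equation}
\label{W}
W(f\otimes G)=\lim_{t\to\infty}e^{itK}Je^{-itk}G
\end{equation}
exists for $f\in C^{\infty}(S)$, $G\in\mathcal G$. Choose $a$ and $\eta$ such that $\eta=1$ on the support of $\widehat G$, and put
\[
\Omega(t)=e^{itK}\eta(K)(KJ+Jk)e^{-itk}G .
\]
Here $\eta(K)K$ is read as a bounded function of $H$. Since $e^{-itk}\to 0$ weakly, Lemma \ref{L4.2} shows that
$\Omega(t)-2e^{itK}Je^{-itk}kG\to 0$. As $k$ maps $\mathcal G$ onto itself, it is enough to prove that $\Omega(t)$ converges.

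Define $\Omega_R$ like $\Omega$, but with $J_R$ in place of $J$. We abbreviate $b=b_R$ and $\delta=\delta(R)$, and we set $g(s)=G(-s)$.
In the following formulae, $g$ and its derivatives are evaluated at $t-\phi(x)$. With $\psi=gb$, we have
\[
\Omega_R(t)=e^{itK}\eta(K)(K\psi+i\psi_t) .
\]
We will need a small correction to this. Let
\begin{gather*}
Y=g\, Db+g'b\,\nabla h , \qquad \Psi=\nabla\phi\cdot Y ,\\
\Xi_R(t)=ie^{itK}\eta(K)\Psi(t), \qquad \Phi_R=\Omega_R+\Xi_R .
\end{gather*}
By \eqref{p}, $|\Psi|\le|Y|\le (|g|+|g'|)w$. So \eqref{w} gives
\begin{equation}
\label{Xi}
\sup_t\|\Xi_R(t)\|^2+\int_{\R}\|\Xi_R(t)\|^2\, dt\lesssim\delta .
\end{equation}
The central estimate is
\begin{equation}
\label{key}
\int_{4R}^{\infty}\left|\langle v,\Phi_R'(t)\rangle\right| dt\lesssim\delta^{1/2}\|v\| \qquad (v\in L^2(\R^d)) .
\end{equation}

To prove it, let $u$ be as in \eqref{u}. Then $i\langle v,\Phi_R\rangle=\langle u,\psi_t+\Psi\rangle-\langle u_t,\psi\rangle$, and hence
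\[
i\langle v,\Phi_R'\rangle=\langle u,\psi_{tt}\rangle+\langle Hu,\psi\rangle+\frac{d}{dt}\langle u,\Psi\rangle .
\]
We evaluate the middle term by \eqref{form}, using $D\psi=Y-g'b\,\omega$. Let $c=2\partial_rb+(d-1)b/r$.
An integration by parts shows that
\[
-\langle Du,g'b\,\omega\rangle=\left\langle u,\, -g''b\,\partial_r\phi+g'(c-\omega\cdot Db)\right\rangle .
\]
Since $\psi_{tt}=g''b$ and $1-\partial_r\phi=\partial_rh$, we obtain
\begin{align*}
\langle u,\psi_{tt}\rangle+\langle Hu,\psi\rangle & =\langle Du,Y\rangle
+\left\langle u,\, g''b\,\partial_rh+g'(c-\omega\cdot Db)-gqb\right\rangle ,\\
\frac{d}{dt}\langle u,\Psi\rangle & =\langle u_t\nabla\phi,Y\rangle
+\left\langle u,\, g''b\,\nabla\phi\cdot\nabla h+g'\,\nabla\phi\cdot Db\right\rangle .
\end{align*}
We add these lines and use $\nabla\phi=\omega-\nabla h$ and $\partial_rh+\nabla\phi\cdot\nabla h=p$. The outcome is
\begin{equation}
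\label{ident}
i\langle v,\Phi_R'\rangle=\langle\mathcal Du,Y\rangle+\langle u,Y_0\rangle+\langle u,g'c\rangle ,
\end{equation}
with $Y_0=g''pb-g'\,\nabla h\cdot Db-gqb$.

Put $g_*=|g|+|g'|+|g''|$. By \eqref{p}, we have $|Y|\le g_*w$ and $|Y_0|\le g_*p^{1/2}w$.
Take absolute values in the first two terms of \eqref{ident}, integrate over $t$, and substitute $t=s+\phi(x)$.
Their contribution to \eqref{key} is at most
\[
\int_{\R}g_*(s)\int\left( |\mathcal Du|+p^{1/2}|u|\right)\Big|_{t=s+\phi(x)}\, w(x)\, dx\, ds .
\]
This is $\lesssim\delta^{1/2}\|v\|$, by the Cauchy-Schwarz inequality, Lemma \ref{L4.1}, and \eqref{w}.
In the third term, $c=2R^{-1}\chi'(r/R)r^{(1-d)/2}f$ has norm $\lesssim R^{-1/2}$. On its support, $\phi\le 2R$, so
$t-\phi\ge t/2$ if $t\ge 4R$. This term is therefore $\lesssim R^{-1/2}t^{-2}\|v\|$, and \eqref{key} is proved.

By \eqref{key}, $\|\Phi_R(t)-\Phi_R(t')\|\lesssim\delta^{1/2}$ for $t,t'\ge 4R$. By \eqref{JJ} and \eqref{Xi}, also
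$\|\Omega(t)-\Phi_R(t)\|\lesssim\delta^{1/2}$ for $t\ge 4R$. Since $\Omega$ does not depend on $R$ and $\delta(R)\to 0$,
the limit $\Omega_{\infty}=\lim\Omega(t)$ exists. We record for later use that
\begin{equation}
\label{rate}
\|\Phi_R(t)-\Omega_{\infty}\|\lesssim\delta^{1/2}\qquad (t\ge 4R) .
\end{equation}

We have now established \eqref{W}. If $\widetilde J$ is built from $\widetilde f$, then
\[
\langle Je^{-itk}G,\widetilde Je^{-itk}\widetilde G\rangle\to\langle f,\widetilde f\rangle\langle G,\widetilde G\rangle .
\]
So $W$ extends to an isometry from $L^2(S)\otimes\overline{\mathcal G}$ into $L^2(\R^d)$. A shift of $t$ in \eqref{W}
shows that $e^{isK}W=W(1\otimes e^{isk})$. Thus the range of $W$ reduces $K$, and $K$ has trivial kernel on it.
Consequently, $H=K^2$ on this subspace, and this part of $H$ is unitarily equivalent to multiplication by $\lambda^2$
on $L^2((0,\infty);L^2(S))$, that is, to $H_0$. Since $H_0$ already has infinite multiplicity on $(0,\infty)$ and
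the negative spectrum of $H$ is discrete, the whole absolutely continuous part of $H$ is equivalent to $H_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1.3}]
We write the Schr{\"o}dinger evolution as a superposition of wave evolutions, as in proofs of
the invariance principle \cite{CG}. This costs a logarithm, as it does in the one-dimensional results of \cite{DM}.
We keep the notation of the previous proof, let $t\to\infty$, and take $R=at/8$.

Define
\[
\rho_t(\tau)=\frac{1}{2\pi}\int\eta(\lambda)e^{i\tau\lambda-it\lambda^2}\, d\lambda ,
\]
so that $\int\rho_t(\tau)e^{-i\tau\lambda}\, d\tau=\eta(\lambda)e^{-it\lambda^2}$. Two integrations by parts show that
\begin{equation}
\label{tail}
|\rho_t(\tau)|\lesssim (t+|\tau|)^{-2} \qquad \textrm{for }\tau\notin[at,3t/a] .
\end{equation}
Let $\mathcal K$ be the spectral subspace of $K$ for $[a,1/a]$; on it, $H=K^2$. For bounded continuous $Z:\R\to\mathcal K$, put
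\[
\mathcal S_tZ=e^{itH}\int\rho_t(\tau)e^{-i\tau K}Z(\tau)\, d\tau .
\]
A constant $Z$ is mapped to $\eta(K)Z$. If $Z$ is square integrable, write $Z(\tau)=\int e^{i\tau\xi}\widetilde Z(\xi)\, d\xi$.
Parseval's identity gives
\[
\mathcal S_tZ=e^{itH}\int\eta(K-\xi)e^{-it(K-\xi)^2}\widetilde Z(\xi)\, d\xi ,
\]
and therefore
\begin{equation}
\label{wiener}
\|\mathcal S_tZ\|\le\int_{|\xi|\le 1/a}\|\widetilde Z(\xi)\|\, d\xi .
\end{equation}

Fix $\zeta\in C_0^{\infty}(a/2,\infty)$ with $\zeta=1$ on $[a,3/a]$, and decompose
\begin{gather*}
\Omega_R=\Omega_{\infty}-\Xi_R+Z_1+Z_2 ,\\
Z_1(\tau)=\zeta(\tau/t)(\Phi_R(\tau)-\Omega_{\infty}), \quad Z_2(\tau)=(1-\zeta(\tau/t))(\Phi_R(\tau)-\Omega_{\infty}) .
\end{gather*}
By \eqref{Xi}, \eqref{wiener}, and Plancherel's theorem, $\|\mathcal S_t\Xi_R\|\lesssim\delta^{1/2}$.
By \eqref{JJ} and \eqref{Xi}, $Z_2$ is bounded uniformly in $t$ and $\tau$, so \eqref{tail} gives $\|\mathcal S_tZ_2\|\lesssim 1/t$.

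The function $Z_1$ is supported by $4R\le\tau\lesssim t$. Hence \eqref{rate} shows that $\|\widetilde Z_1(\xi)\|\lesssim t\delta^{1/2}$.
Moreover, by \eqref{key} and \eqref{rate},
\[
|\xi|\,\|\widetilde Z_1(\xi)\|\le\sup_{\|v\|=1}\int|\langle v,Z_1'(\tau)\rangle|\, d\tau\lesssim\delta^{1/2} .
\]
We insert these two bounds into \eqref{wiener} and obtain $\|\mathcal S_tZ_1\|\lesssim\delta^{1/2}\log t$. This tends to zero, by \eqref{delta}.
Altogether, with $G_t=e^{-itk^2}G$,
\begin{equation}
\label{conv}
e^{itH}\eta(K)(KJ_R+J_Rk)G_t=\mathcal S_t\Omega_R\to\eta(K)\Omega_{\infty} .
\end{equation}

The free evolution in one dimension satisfies $\|G_t\|_{\infty}\lesssim t^{-1/2}$ and
$\|G_t'\|_1\lesssim(\|G_t'\|_2\|rG_t'\|_2)^{1/2}\lesssim t^{1/2}$. Also, $\int_0^{2R}|G_t|^2\, dr\to 0$, by the
argument that gave \eqref{tail}. The same holds for $kG_t$. So \eqref{JJ} lets us replace $J_R$ by $J$ in \eqref{conv}.
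Since $e^{-itk^2}\to 0$ weakly, Lemma \ref{L4.2} then shows that $e^{itH}JkG_t$ converges.
Thus $e^{itH}Je^{-itk^2}G$ converges for every $G\in\mathcal G$.

Finally, recall \cite[Theorem IX.31]{ReSi} that for $y\in L^2(\R^d)$,
\[
(e^{-itH_0}y)(x)-(2it)^{-d/2}e^{i|x|^2/(4t)}\,\widehat y\left(\frac{x}{2t}\right)\to 0
\]
in norm. We use this in dimensions $d$ and $1$. It shows that
$e^{-itH_0}y-Je^{-itk^2}G\to 0$ if
\[
\widehat y(\lambda\omega)=i^{(d-1)/2}\lambda^{(1-d)/2}\widehat G(\lambda)f(\omega) .
\]
These $y$ span a dense subspace, so $e^{itH}e^{-itH_0}$ converges strongly as $t\to\infty$.
Complex conjugation gives the limit as $t\to-\infty$.
\end{proof}

\section{An example}
\begin{proof}[Proof of Theorem \ref{T1.2}]
We use a radial potential with random signs. Replacing $e_n$ by $\min\{e_n,n^{-2/d}\}$ preserves the
divergence of the series, by Cauchy's condensation test. So we may assume that $e_n\le n^{-2/d}$.
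Put $n_0=\rho_0=0$ and, for $m\ge 1$,
\[
n_m=4\cdot 8^d\, 2^{dm}, \qquad \ell_m=\left\lceil (2/e_{n_m})^{1/2}\right\rceil, \qquad \rho_m=2^m\ell_m .
\]
Then $\ell_m$ is non-decreasing, and $\ell_m\ge 2^m$. The terms of our series with $n_m<n\le n_{m+1}$ add up to
$O(2^m/\ell_m)$, so $\sum 2^m/\ell_m=\infty$. Let $a_n=1/\ell_m$ for $\rho_{m-1}\le n<\rho_m$.
This sequence decreases to zero, and $\sum a_n^2=\infty$ because $\rho_m\ge 2\rho_{m-1}$.

Fix a real $U\in C_0^{\infty}(0,1)$ with $U\not\equiv 0$, $|U|\le 1$. For signs $\sigma_n=\pm 1$, define
\[
B(r)=\sum_{n\ge 1}\sigma_na_nU(r-n), \qquad V=\dv (B(r)\,\omega)=B'+\frac{d-1}{r}\, B .
\]
This potential is smooth and tends to zero. Also, $|B(r)|\le r^{-1/2}$, since $\rho_m\le\ell_m^2$.

We first check that $E_n\le e_n$ for every choice of signs. An integration by parts gives
$Q_{\pm}(f)\ge\frac{1}{2}\|\nabla f\|^2-2\|Bf\|^2$. For each $m\ge 0$, we have
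\[
B^2\le\ell_{m+1}^{-2}+\sum_{j=1}^m\ell_j^{-2}1_{\{r<\rho_j\}} .
\]
For $1\le j\le m$, divide $[-\rho_j,\rho_j]^d$ into $\lceil 2^{2+(m+j)/2}\rceil^d$ congruent cubes. Their sides are at most
$2^{(j-m)/2}\ell_j/2$, and there are at most $n_m/2$ cubes in total. If $f$ has mean zero on all of them, then
Poincar{\'e}'s inequality yields
\[
2\sum_{j=1}^m\ell_j^{-2}\int_{r<\rho_j}|f|^2\, dx\le\sum_{j=1}^m\frac{2^{j-m}}{2\pi^2}\,\|\nabla f\|^2\le\frac{1}{2}\|\nabla f\|^2 ,
\]
so $Q_{\pm}(f)\ge -2\ell_{m+1}^{-2}\|f\|^2$. By the min-max principle, for $n_m<n\le n_{m+1}$,
\[
E_n\le 2\ell_{m+1}^{-2}\le e_{n_{m+1}}\le e_n .
\]

Now separate variables. Then $H$ becomes a direct sum of half line operators whose potentials differ from $B'$
by integrable functions on $(1,\infty)$. The absolutely continuous spectrum is unchanged by a Dirichlet condition
at $r=1$ and by integrable perturbations, and the pieces on $(0,1)$ have discrete spectrum. So it suffices to
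find signs for which $-d^2/dr^2+B'$ on $(1,\infty)$ has no absolutely continuous spectrum.

By a theorem of Last-Simon \cite{LS}, the absolutely continuous part of the spectral measure of a half line operator
with bounded potential gives zero weight to the energies at which the norms of the transfer matrices
from $1$ to $n$ tend to infinity as $n\to\infty$. We verify this growth by the method of Kiselev-Last-Simon \cite{KLS}.
Let the $\sigma_n$ be independent, with mean zero. Fix $\lambda>0$ such that
\[
e^{4i\lambda}\not=1, \qquad \beta_1:=\int U(r)e^{-2i\lambda r}\, dr\not=0 ;
\]
this excludes only countably many values.

Let $y$ be the solution of $-y''+B'y=\lambda^2y$ with $y(1)=0$, $y'(1)=1$, and put $Z=e^{-i\lambda r}(y+y'/(i\lambda))$. Then
\[
Z'=\frac{B'}{2i\lambda}\left( Z+e^{-2i\lambda r}\,\overline Z\right) .
\]
Write $\mu_n=\sigma_na_n$ and $\zeta_n=e^{-2i\lambda n}\,\overline{Z(n)}/Z(n)$. Solving across $[n,n+1]$, we obtain
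\[
\frac{Z(n+1)}{Z(n)}=\alpha(\mu_n)+\beta(\mu_n)\zeta_n ,
\]
with analytic functions $\alpha$, $\beta$ that do not depend on $n$. Constancy of the Wronskian means that
$|\alpha|^2-|\beta|^2=1$. Since $\int U'=0$, we have $\alpha(\mu)=1+O(\mu^2)$ and
$\beta(\mu)=\beta_1\mu+\beta_2\mu^2+O(\mu^3)$. It follows that
\begin{multline*}
\log\left|\frac{Z(n+1)}{Z(n)}\right|=\frac{1}{2}|\beta_1|^2a_n^2+\sigma_na_n\re(\beta_1\zeta_n)\\
+a_n^2\re\left(\beta_2\zeta_n-\frac{1}{2}\beta_1^2\zeta_n^2\right)+O(a_n^3) .
\end{multline*}

We sum over $1\le n\le N$ and compare with $s_N=\sum_{n=1}^Na_n^2\to\infty$. The error terms contribute $o(s_N)$.
Next, $\zeta_{n+1}=e^{-2i\lambda}\zeta_n+O(a_n)$, so for $j=1,2$,
\[
(1-e^{-2ij\lambda})\, a_n^2\zeta_n^j=a_n^2(\zeta_n^j-\zeta_{n+1}^j)+O(a_n^3) .
\]
The first term on the right has bounded partial sums because $a_n$ is monotone. Hence $\sum_{n\le N}a_n^2\zeta_n^j=o(s_N)$.
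Finally, $\zeta_n$ depends only on $\sigma_1,\ldots,\sigma_{n-1}$, and $\sum a_n^2/s_n^2<\infty$. The martingale convergence
theorem and Kronecker's lemma show that $\sum_{n\le N}\sigma_na_n\re(\beta_1\zeta_n)=o(s_N)$ almost surely.

We conclude that $\log|Z(N)|/s_N\to|\beta_1|^2/2>0$ almost surely. By Fubini's theorem, there is a single choice of signs
for which $|Z(N)|\to\infty$ at almost every $\lambda>0$. For these signs, $\sigma_{ac}(H)=\emptyset$.
\end{proof}

\end{document}
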